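# Gersten's conjecture with rational coefficients, Bloch's formula, and K₁ of surfaces over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Gersten's conjecture is false with rational coefficients, in every positive residue characteristic. We determine exactly at which terms the rational Gersten complex of a regular local ring can fail to be exact. We also show that Bloch's formula fails for regular schemes in every codimension $n\ge3$. In the positive direction, we prove the conjectures of Parshin and Bass for $K_1$ of all surfaces over finite fields, and Bloch's conjecture on $SK_1$ of curves over global function fields.

## 1. Introduction

For a Noetherian scheme $X$, let $\mathcal G_n(X)$ be the Gersten complex, with
$$\mathcal G_n^c(X)=\bigoplus_{x\in X^{(c)}}K_{n-c}(k(x)).$$
Gersten's conjecture says that $\mathcal G_n(A)$ resolves $K_n(A)$ for every regular local ring $A$. Its main consequence would be Bloch's formula $H^n(X,\mathcal K_n)\cong CH^n(X)$ for regular schemes.

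### Previous results

Quillen [Qu] and Panin [Pa] proved the conjecture in equal characteristic. Skalit [Sk], building on [GiL] and [GeL], treated unramified rings of mixed characteristic. He proved the conjecture for them with finite coefficients, and proved integrally that $H^c(\mathcal G_n(A))=0$ for $c\ge2$. He reduced the remaining unramified statement to a case that follows from Parshin's conjecture.

For ramified rings, Feld [Fe] disproved injectivity with $\mathbb Z/3$ coefficients. OpenAI [O1, O2] then disproved integral injectivity for $K_5$ and $K_3$ in residue characteristic $5$. Those classes are detected modulo $5$, and both papers explicitly leave open whether they survive rationally. Their theorems do not address the other terms of the complex or Bloch's formula. Li [Li, Theorem 3.1] proved that the complex for $K_2$ is always exact at its first two terms.

Parshin's conjecture says that $K_i(X)$ is torsion for $i>0$ when $X$ is smooth and projective over a finite field. It is known for curves [Ha] and for special varieties with finite-dimensional motive [So1, Ka, Gre]. Kondo and Yasuda [KY] treated $K_1$ of elliptic surfaces. For a general surface, $K_1$ was known to be finite only modulo a uniquely divisible group.

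### New results

**Theorem A.** *Fix a prime $p$. Let $A$ range over the regular local rings of mixed characteristic $(0,p)$, and put $F=\operatorname{Frac}A$.*

1. *The map $K_n(A)_{\mathbb Q}\to K_n(F)_{\mathbb Q}$ is injective for all $A$ if and only if $n\le2$.*
2. *The map $K_n(A)_{\mathbb Q}\to H^0(\mathcal G_n(A))_{\mathbb Q}$ is surjective for all $A$ if and only if $n\le3$.*
3. *For $c\ge1$, the group $H^c(\mathcal G_n(A))_{\mathbb Q}$ vanishes for all $A$ if and only if $n\le c+2$.*

*Rational injectivity also fails for Milnor K-theory in every degree $n\ge3$.*

The "if" statements are essentially due to Soulé [So2], and the "only if" statements are new. The simplest counterexample is a non-torsion class in $K_3$ of
$$\big(\mathbb Z[x,y,z]/(xy+z^2+p)\big)_{(x,y,z)}.$$

**Theorem B.** *For every prime $p$ and every $n\ge3$ there is a regular affine scheme $X$, flat and of finite type over $\mathbb Z_{(p)}$, such that the kernel of $H^n(X,\mathcal K_n)\to CH^n(X)$ is not torsion. For even $n$ one can arrange that $CH^n(X)=0$.*

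For $n\le2$ this map is rationally an isomorphism, by §3.1.

**Theorem C.** *Let $X$ be a smooth projective variety of dimension $d$ over a finite field. Then $CH_0(X,1)=H^{d-1}(\mathcal G_d(X))$ is torsion. If $X$ is a surface, then $K_1(X)$ is finite.*

**Corollary D.**

1. *(Bass's conjecture [Ba] for $K_1$ of surfaces in characteristic $p$.) The group $K_1'(Y)$ is finitely generated for every finite type $\mathbb F_p$-scheme $Y$ of dimension at most $2$.*
2. *(Bloch's conjecture [Bl, Remark 1.24] in characteristic $p$.) If $C$ is a smooth projective geometrically connected curve over a global function field $k$, then $V(C)=\ker(SK_1(C)\to k^\times)$ is torsion.*

We do not settle the integral conjecture for unramified rings. Theorem C concerns only $K_1$, whereas Skalit's reduction needs Parshin's conjecture in higher degrees.

As in [Fe] and [O1], our counterexamples are pushed forward from a ramified subscheme that splits after base change. We push forward a Borel class and detect it on a vanishing cycle, using the archimedean regulator. The proof of Theorem C, in §5, is independent of this. It is a positivity argument in the spirit of Garland [Ga], and uses the codegree criterion for quasi-random graphs [CGW].

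## 2. Weights, regulators and a vanishing cycle

In §§2–4, all K-groups and K-sheaves are tensored with $\mathbb Q$.

### 2.1. Weights

For a regular local ring $A$, Quillen's spectral sequence has the form
$$E_2^{c,-n}=H^c(\mathcal G_n(A))\Rightarrow K_{n-c}(A).$$
We use two results of Soulé [So2].

* Adams operations decompose this spectral sequence into weights. The weight $j$ part of a summand $K_i(k(x))$ in column $c$ is $K_i(k(x))^{(j-c)}$.
* For a local ring, $K_i$ has weights at most $i$. For a field and $i\le2$, it is pure of weight $i$.

### 2.2. Regulators

Fix $m\ge2$. For the function field $E$ of a complex variety, put $H^s(E)=\varinjlim H^s(U(\mathbb C),\mathbb R)$, the limit being over smooth models $U$. Beilinson's Chern character [Be] gives
$$\rho:K_{s+2m-1}(E)\to H^{s+1}_{\mathcal D}(E,\mathbb R(s+m))\cong H^s(E).$$
The isomorphism holds because the Hodge filtration step $F^{s+m}$ vanishes on $H^s$ and $H^{s+1}$. We suppress Tate twists and signs that depend only on degrees.

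By Gillet's Riemann–Roch theorem [Gi], the maps $\rho$ commute with residues. They therefore map the Gersten complexes of a smooth complex variety to the $E_1$-page of its Betti coniveau spectral sequence. By multiplicativity, for $u\in K_{2m-1}(\mathbb C)$,
$$\rho(u\cdot\{f_1,\dots,f_s\})=\rho(u)\,(f_1)\cup\dots\cup(f_s),$$
where $(f)\in H^1$ is the class of $f$. For a $\mathbb Z_{(p)}$-scheme $U$, we apply $\rho$ after flat pullback to $U_{\mathbb C}$.

Let $\varpi^2=(-1)^{m+1}p$, and let $R=\mathbb Z_{(p)}[\varpi]$, a discrete valuation ring. By Borel's theorem [Bo], the dimension of $K_{2m-1}(R)=K_{2m-1}(\mathbb Q(\varpi))$ exceeds that of $K_{2m-1}(\mathbb Q)$ by one. So we may fix a nonzero Galois anti-invariant class
$$u\in K_{2m-1}(R).$$
It has weight $m$. The regulator is injective ([Bo], [Bu]), so the values of $\rho(u)$ at the two embeddings $R\to\mathbb C$ are $\lambda$ and $-\lambda$, with $\lambda\ne0$.

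### 2.3. The vanishing cycle

For $c\ge1$, let
$$Q_c=\operatorname{Spec}\mathbb Z_{(p)}[x_1,\dots,x_c,y_1,\dots,y_c,z]\Big/\Big(\sum x_iy_i+z^2-\varpi^2\Big).$$
Let $o$ be the closed point $x=y=z=0$. The subscheme $Z=\{x_1=\dots=x_c=0\}$ is isomorphic to $\mathbb A^c_R$. Over $\mathbb C$ it splits into $Z_\pm=\{x=0,\ z=\pm\varpi\}$. Since $Z$ is a complete intersection, $[Z_+]+[Z_-]=0$ in cohomology.

Let $T=\mathbb G_m^r$, with $r\ge0$ and coordinates $t_i$. Put $\tau=(t_1)\cup\dots\cup(t_r)$.

**Lemma 2.1.** *Let $U\to Q_c\times T$ be a smooth morphism of finite type whose image meets $o\times T$. Then*
$$\kappa=[Z_+]\cup\tau\in H^{2c+r}(U(\mathbb C),\mathbb Q)$$
*is nonzero. It remains nonzero on the complement of any closed subset of $U_{\mathbb C}$ of codimension greater than $c$.*

*Proof.* Let $\mathcal O$ be a valuation ring of $\overline{\mathbb Q}$ above $p$, with residue field $\mathbb F$. Consider the smooth $\mathcal O$-scheme
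$$Q':\quad \sum X_iY_i=W(1-W).$$
The substitution
$$x_i=2\varpi X_i,\qquad y_i=2\varpi Y_i,\qquad z=\varpi(1-2W)$$
defines a map $Q'\to Q_c$. It is an isomorphism over $\overline{\mathbb Q}$, and it contracts the special fibre to $o$. The closure of $Z_+$ in $Q'$ is the smooth subscheme $Z'=\{X=0,\ W=0\}$.

The scheme $U'=U\times_{Q_c}Q'$ is smooth over $\mathcal O$, with generic fibre $U_{\overline{\mathbb Q}}$. Its special fibre is $Q'_{\mathbb F}\times T'$, where $T'$ is nonempty and smooth over $T_{\mathbb F}$. For $\ell\ne p$, smooth base change gives
$$H^*(U_{\overline{\mathbb Q}},\mathbb Q_\ell)\cong H^*(U',\mathbb Q_\ell)\longrightarrow H^*(Q'_{\mathbb F},\mathbb Q_\ell)\otimes H^*(T',\mathbb Q_\ell).$$
This map sends $\kappa$ to $[Z'_{\mathbb F}]\otimes\tau$. We check that both factors are nonzero.

The middle cohomology of the projective closure of $Q'_{\mathbb F}$ has as a basis the two $c$-planes cut out by $X=0$. The kernel of restriction to $Q'_{\mathbb F}$ is spanned by their sum, because the hyperplane section at infinity is a smooth quadric of odd dimension. Hence $[Z'_{\mathbb F}]\ne0$.

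The class $\tau$ is nonzero on every dense open subset of $T_{\mathbb F}$, by iterated residues. Over some such open set, $T'$ has a finite étale multisection. A trace argument gives $\tau\ne0$ on $T'$. Thus $\kappa\ne0$.

Finally, $\kappa$ spans a Hodge substructure of weight $2c+2r$. Cohomology of degree $i$ with supports in codimension at least $e$ has weights at most $2i-2e$, as one sees by stratifying the support and using purity. For $i=2c+r$ and $e=c+1$, this bound is $2c+2r-2$. ∎

## 3. Proof of Theorem A

### 3.1. The exact positions

Let $A$ be any regular local ring, and let $i\le2$. The group $E_2^{c,-c-i}$ is pure of weight $c+i$.

For $s\ge2$, a differential $d_s$ leaving this position has target of weight $c+s+i-1>c+i$. A differential $d_s$ entering it has source of weights at most $c-s+i+1<c+i$. So the group is a subquotient of $K_i(A)$, which has weights at most $i$. It therefore vanishes for $c\ge1$.

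This is the "if" part of (3). The "if" parts of (1) and (2) follow from it and the spectral sequence.

### 3.2. The counterexamples

Take $m=2$. Let $A_{c,r}$ be the local ring of $Q_c\times T$ at the generic point of $o\times T$. It has dimension $2c+1$, and its maximal ideal is generated by the $x_i$, the $y_i$ and $z$. So it is regular.

Let $A$ be $A_{c,r}$, its henselization, or its strict henselization. The class
$$u\cdot\{t_1,\dots,t_r\}\in K_{r+3}(Z\times T)$$
defines a permanent cycle $\zeta\in\mathcal G^c_{c+r+3}(A)$, of weight $c+r+2$.

Suppose that $\zeta$ is a coboundary. By continuity, it is already a coboundary on some étale $U\to Q_c\times T$ whose image meets $o\times T$. Then
$$\rho(\zeta)=\lambda\big((Z_+,\tau)-(Z_-,\tau)\big)$$
is a coboundary on the $E_1$-page of the Betti coniveau spectral sequence of $U_{\mathbb C}$. Its Gysin image $2\lambda\kappa$ is therefore supported in codimension greater than $c$. This contradicts Lemma 2.1. Hence
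$$H^c(\mathcal G_{c+r+3}(A))\ne0\qquad(c\ge1,\ r\ge0),$$
which proves (3).

Take $c=1$. No differential $d_s$ with $s\ge2$ enters column $1$, so $\zeta$ survives. The pushforward of $u\cdot\{t_1,\dots,t_r\}$ is thus a nonzero element of $K_{r+3}(A)$ that vanishes after inverting $x_1$. This proves (1).

This element has weight $r+3$. For a local ring with infinite residue field, $K_n^M(A)_{\mathbb Q}\cong K_n(A)^{(n)}$ ([NS], [So2]). Taking $A$ strictly henselian gives the assertion about Milnor K-theory.

Take $c=2$. Now $\zeta$ has weight $r+4$, while $K_{r+3}(A)$ has weights at most $r+3$. So $\zeta$ is hit by a differential, and the only possible one is
$$d_2:H^0(\mathcal G_{r+4}(A))\to H^2(\mathcal G_{r+5}(A)).$$
This map is therefore nonzero. It vanishes on the image of $K_{r+4}(A)$, which proves (2). ∎

## 4. Proof of Theorem B

We spread the local counterexample along a closed set that has the Zariski cohomology of a sphere.

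### 4.1. The scheme

Fix $m\ge2$ and $r\ge1$, and put $n=2m-1$. Let
$$\Delta=\operatorname{Spec}\mathbb Z_{(p)}[s_0,\dots,s_{r+1}]\Big/\Big(\sum s_i-1\Big),\qquad z=s_0\cdots s_{r+1},$$
$$X=\{xy+z^2=\varpi^2\}\subset\mathbb A^2\times\Delta.$$
The scheme $X$ is integral, with dense open subset $X[1/x]\cong\mathbb G_m\times\Delta$. Let $F$ be its function field.

The scheme $X$ is also regular.

* Where $x$ or $y$ is invertible, it is smooth over $\mathbb Z_{(p)}$.
* At the other points of characteristic $p$, its equation is congruent to $\pm p$ modulo the square of the maximal ideal of the smooth ambient scheme.
* In characteristic zero it is smooth, because the critical values of $z$ are $0$ and $(r+2)^{-r-2}$, which differ from $\pm\varpi$.

Let $\Sigma=\{x=y=z=0\}$. This is the union of the $r+2$ faces of $\Delta_{\mathbb F_p}$. All nonempty intersections of faces are irreducible, and the nerve of this closed cover is an $r$-sphere. Hence
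$$H^r_{\rm Zar}(\Sigma,\mathbb Q)=\mathbb Q.\tag{1}$$

Write $Z$ and $Z_\pm$ for the pullbacks under $X\to Q_1$. The complex divisors $Z_\pm$ are irreducible. Indeed, after eliminating $s_0$, the polynomial $z\mp\varpi$ is quadratic in $s_1$ with unit constant term, and its reverse is Eisenstein at $s_2$.

Let $\xi\in K_n(X)$ be the pushforward of $u$ from the $R$-scheme $Z$.

**Lemma 4.1.** *The class $\xi$ vanishes in $K_n(\mathcal O_{X,w})$ for every $w\notin\Sigma$.*

*Proof.* The subscheme $\widetilde Z=\{x=0,\ z=\varpi\}$ of $X_R$ maps isomorphically to $Z$. So $\xi$ is the pushforward of $[\mathcal O_{\widetilde Z}]\cdot u\in K_n'(X_R)$.

On $X_R$ we have $xy=(\varpi-z)(\varpi+z)$. At a point of $\widetilde Z$ not above $\Sigma$, either $y$ or $\varpi+z$ is a unit, so $\widetilde Z$ is Cartier there. Its ideal is therefore free over the semilocal ring $\mathcal O_{X,w}\otimes R$, and $[\mathcal O_{\widetilde Z}]=0$ over that ring. ∎

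Put $\mathcal N=\ker(\mathcal K_n\to K_n(F))$. By the lemma, $\xi$ defines a map of sheaves $\mathbb Q_\Sigma\to\mathcal N$.

### 4.2. Detection

We use the following sheaves on $X_{\rm Zar}$:

* $\mathcal I$ is the image of $\mathcal K_{n+1}$ in the constant sheaf $K_{n+1}(F)$.
* $\mathcal M$ is the sheafified $K_n$ of the category of torsion coherent sheaves.
* $\mathcal D$ is the flasque sheaf $U\mapsto\operatorname{Div}(U_{\mathbb C})\otimes\mathbb R$.

Localization and the regulator give a commutative diagram with exact rows:
$$\begin{array}{ccccccccccc}
0&\to&\mathcal I&\to&K_{n+1}(F)&\to&\mathcal M&\to&\mathcal N&\to&0\\
&&\downarrow&&\downarrow\rho&&\downarrow\rho&&\downarrow\\
0&\to&\mathcal H&\to&H^1(\mathbb C(X))&\to&\mathcal D&\to&\mathcal C&\to&0.
\end{array}\tag{2}$$
Here $\mathcal H$ and $\mathcal C$ are defined as the kernel and cokernel of the residue map.

The stalk $\mathcal C_w$ is the span of the divisor classes in $\varinjlim_{U\ni w}H^2(U(\mathbb C),\mathbb R)$. Since $X[1/x]_{\mathbb C}$ has trivial Picard group, $\mathcal C$ is generated by the section $[Z_+]$.

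The image of $\xi$ in $\mathcal C$ is $2\lambda[Z_+]$, so the support of $[Z_+]$ lies in $\Sigma$. The map $X\to Q_1$ is smooth at the generic points of $\Sigma$. By Lemma 2.1, applied with no torus factor, the support contains those points. The support of a section is closed, so
$$\mathcal C\cong\mathbb R_\Sigma.$$

The two middle sheaves in the bottom row of (2) are flasque. Hence $H^r(X,\mathcal C)\cong H^{r+2}(X,\mathcal H)$. Together with (1), this shows that the composite
$$H^r(X,\mathbb Q_\Sigma)\to H^r(X,\mathcal N)\xrightarrow{\ \delta\ }H^{r+2}(X,\mathcal I)\tag{3}$$
is nonzero, where $\delta$ is the double connecting map of the top row.

**Lemma 4.2.** *The map $\delta$ factors as*
$$H^r(X,\mathcal N)\to H^r(X,\mathcal K_n)\to H^{r+2}(X,\mathcal K_{n+1})\to H^{r+2}(X,\mathcal I),$$
*where the outer maps are the natural ones.*

*Proof.* Since we work rationally, the localization fibre sequence is represented by a short exact sequence $0\to E'\to E\to E''\to0$ of complexes of sheaves. Put
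$$P=\{e\in E_{n+1}/dE_{n+2}:de\in E'_n\}.$$
There is an exact sequence
$$0\to\mathcal K_{n+1}\to P\xrightarrow{d}\ker(d|_{E'_n})\to\mathcal N\to0.$$
It maps to the top row of (2), by the identity on $\mathcal N$. It also maps, by the identity on $\mathcal K_{n+1}$, to the exact sequence
$$0\to\mathcal K_{n+1}\to E_{n+1}/dE_{n+2}\to\ker(d|_{E_n})\to\mathcal K_n\to0.$$
The lemma follows from naturality of connecting maps. ∎

By (3) and Lemma 4.2, a generator of (1) gives nonzero classes
$$\alpha\in H^r(X,\mathcal K_n),\qquad\beta\in H^{r+2}(X,\mathcal K_{n+1}).$$

### 4.3. Conclusion

For odd codimension, take $r=n$. The map $H^n(X,\mathcal K_n)\to CH^n(X)_{\mathbb Q}$ is induced by the augmentation of the sheafified Gersten complex. That augmentation kills $\mathcal N$, so $\alpha$ lies in the kernel.

For even codimension $n+1$, take $r=n-1$. Then $\beta$ is a nonzero element of $H^{n+1}(X,\mathcal K_{n+1})$, and it remains to show that $CH^{n+1}(X)=0$.

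The open set $X[1/x]$ has no Chow groups in positive codimension. Its complement is $\mathbb A^1\times W$, where $W=\{z=\varpi\}\subset\Delta_R$ has dimension $n$. By localization and homotopy invariance, $CH^n(W)$ surjects onto $CH^{n+1}(X)$.

Every point of codimension $n$ in $W$ is a closed point of the special fibre. It lies on a face $\mathbb A^r_{\mathbb F_p}$, where its class is zero. Hence $CH^n(W)=0$. ∎

## 5. Proof of Theorem C

In this section K-groups are integral, and $\mathbb F=\overline{\mathbb F}_p$.

### 5.1. A functional equation

Let $X$ be a smooth connected projective surface over $\mathbb F$. Let $\mathcal L$ be the $k$-th power of a very ample line bundle, with $k\ge5$. Put
$$V=H^0(X,\mathcal L),\qquad v=\dim V,\qquad N=\mathcal L\cdot\mathcal L.$$
Every finite subscheme of $X$ of length at most $6$ imposes independent conditions on $V$.

Let $S\subset V$ be the open set of sections $s$ whose zero scheme $C_s$ is a smooth curve. These curves are ample, hence irreducible.

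**Proposition 5.1.** *Let $w(x,s)$ be any real-valued function, defined for $s\in S(\mathbb F)$ and $x\in C_s(\mathbb F)$. Suppose that*
$$\sum_{x\in C_s\cap C_t}\big(w(x,s)-w(x,t)\big)=0\tag{4}$$
*whenever $C_s$ and $C_t$ are transverse. Then $w(x,s)$ is independent of $s$.*

For $x\ne y$, let $V_{xy}$ be the space of sections vanishing at $x$ and $y$, and put $S_{xy}=S\cap V_{xy}$. A dimension count shows that $S_{xy}$ is dense in $V_{xy}$. It also shows that a general member is transverse to any given smooth curve.

**Lemma 5.2.** *Let $s,s'\in S_{xy}$, with $C_s\ne C_{s'}$. As $t$ varies over the members of $S_{xy}$ transverse to both curves, the monodromy group of the two sets*
$$(C_s\cap C_t)\smallsetminus\{x,y\},\qquad(C_{s'}\cap C_t)\smallsetminus\{x,y\}$$
*is $\mathfrak S_{N-2}\times\mathfrak S_{N-2}$.*

*Proof.* Consider triples $(a,b,t)$, where $a,b$ are distinct points of $C_s\smallsetminus\{x,y\}$ and $t\in V_{xy}$ vanishes at both. They form a vector bundle over an irreducible variety. So the monodromy is $2$-transitive on the first set.

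Fix $a\in C_s\smallsetminus C_{s'}$. Let $t_0$ be general among the members of $V_{xy}$ that vanish on the divisor $2a$ of $C_s$. Tangency to $C_s$ or $C_{s'}$ at a prescribed point outside $\{a,x,y\}$ imposes two further conditions. Higher contact at $a$, $x$ or $y$ imposes one. Thus $t_0$ has simple zeros on $C_{s'}$, and simple zeros on $C_s$ apart from a double zero at $a$.

Over the strict henselization of $V_{xy}$ at $t_0$, the two universal intersections therefore split into sections, except for one piece of degree two at $a$. This piece is irreducible, because it is the strict henselization of the smooth incidence variety
$$\{(b,t):b\in C_s\smallsetminus\{x,y\},\ t\in V_{xy},\ t(b)=0\}.$$
So the monodromy group contains an element $(\sigma,1)$ with $\sigma$ a transposition. By $2$-transitivity, its conjugates generate $\mathfrak S_{N-2}\times1$. The other factor follows by symmetry. ∎

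*Proof of Proposition 5.1.* Choose a finite field of definition for $X$ and $\mathcal L$, and let $\mathbb F_q$ range over its finite extensions. In this proof all points and sections are $\mathbb F_q$-rational. The error terms $o(\cdot)$, as $q\to\infty$, are uniform in all points, sections and functions.

**Step 1: quasi-randomness.** For $s,t\in S$, put $e(s,t)=1$ if $C_s$ and $C_t$ meet transversally in $N$ rational points, and $e(s,t)=0$ otherwise. Let $\mu=1/(N-2)!$.

Fix $x\ne y$, and let $\mathbb E$ denote the average over $S_{xy}$. This set has $(1+o(1))q^{v-2}$ elements.

By Lemma 5.2, the covers that order the residual intersection points with one curve, or with two distinct curves, are geometrically irreducible. They lie in a family of finite type, so the Lang–Weil estimate applies to them uniformly. It gives
$$\mathbb E_t\,e(s,t)=\mu+o(1),\qquad\mathbb E_t\,e(s,t)e(s',t)=\mu^2+o(1)\tag{5}$$
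for all $s,s'\in S_{xy}$ with $C_s\ne C_{s'}$.

Put $\theta=e/\mu-1$, a bounded function. By (5), $\mathbb E_t\,\theta(s,t)\theta(s',t)=o(1)$ outside a proportion $o(1)$ of the pairs $(s,s')$. For real functions $f,g$ on $S_{xy}$, two applications of Cauchy–Schwarz give
$$\big|\mathbb E_{s,t}\,\theta(s,t)f(s)g(t)\big|^2\le\mathbb E(f^2)\,\mathbb E(g^2)\Big(\mathbb E_{s,s'}\big(\mathbb E_t\,\theta(s,t)\theta(s',t)\big)^2\Big)^{1/2}=o(1)\,\mathbb E(f^2)\,\mathbb E(g^2).$$
Combining this with the first estimate in (5), we obtain
$$\frac{q^{2-v}}{2\mu}\sum_{s,t}e(s,t)\big(f(s)-f(t)\big)\big(g(s)-g(t)\big)=\sum fg-q^{2-v}\Big(\sum f\Big)\Big(\sum g\Big)+o(1)\sum(f^2+g^2).\tag{6}$$
All sums in (6) are over $S_{xy}$.

**Step 2: three estimates.** Subtracting a function of $x$ from $w$ preserves (4). For the given $q$, we may therefore assume that
$$\sum_{s\in S:\,s(x)=0}w(x,s)=0\qquad\text{for every }x.$$
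Write $\|w\|^2=\sum_{x,s}w(x,s)^2$. By Weil's bound each $C_s$ has $(1+o(1))q$ points, so
$$\sum_{x\ne y}\sum_{s\in S_{xy}}w(x,s)^2=(1+o(1))\,q\,\|w\|^2.\tag{7}$$
Also,
$$\sum_{x\ne y}\sum_{s\in S_{xy}}w(x,s)w(y,s)=\sum_s\Big(\sum_{x\in C_s}w(x,s)\Big)^2-\|w\|^2\ge-\|w\|^2.\tag{8}$$

Put $\gamma(x,y)=\sum_{s\in S_{xy}}w(x,s)$. For fixed $x$, consider the functions
$$\chi_y(s)=\mathbf 1_{s(y)=0}-1/q\qquad(y\ne x)$$
on the space of all sections vanishing at $x$. They are pairwise orthogonal for counting measure, because three points impose independent conditions. Each has squared norm at most $q^{v-2}$.

Extend $w(x,\cdot)$ by zero to this space. Our normalization gives $\gamma(x,y)=\langle w(x,\cdot),\chi_y\rangle$. Bessel's inequality, summed over $x$, yields
$$q^{2-v}\sum_{x\ne y}\gamma(x,y)^2\le\|w\|^2.\tag{9}$$

**Step 3: positivity.** Suppose $e(s,t)=1$, and write $d_x=w(x,s)-w(x,t)$. Squaring (4) gives
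$$0=\sum_{\substack{x,y\in C_s\cap C_t\\x\ne y}}\Big(\frac{d_x^2}{N-1}+d_xd_y\Big).$$
Sum over all such pairs $(s,t)$, exchange the order of summation, and apply (6) for each $(x,y)$. By (7), the total error is $o(q)\|w\|^2$. We get
$$0=\sum_{x\ne y}\left[\frac{\sum_sw(x,s)^2-q^{2-v}\gamma(x,y)^2}{N-1}+\sum_sw(x,s)w(y,s)-q^{2-v}\gamma(x,y)\gamma(y,x)\right]+o(q)\|w\|^2,$$
where the inner sums are over $S_{xy}$. By (7), (8) and (9),
$$0\ge\Big(\frac q{N-1}-3-o(q)\Big)\|w\|^2.$$
So the normalized function vanishes for large $q$. That is, the original $w(x,s)$ is independent of $s$ on $\mathbb F_q$-rational pairs. Any finite collection of pairs is rational over arbitrarily large finite fields, and the proposition follows. ∎

### 5.2. From the functional equation to cycles

A *chain* is an element of $\bigoplus_C\mathbb F(C)^\times\otimes\mathbb Q$, where $C$ runs over the integral curves of a variety. We write its terms as $(C,f)$. A *cycle* is a chain with divisor zero. A *boundary* is a rational combination of tame symbols.

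By a transfer argument, the first assertion of Theorem C amounts to this: on a smooth connected projective variety $X$ over $\mathbb F$, every cycle $z$ is a boundary. This is clear for $d\le1$, since $\mathbb F^\times$ is torsion.

**Step 1: reduction to smooth curves on a smooth surface.** If $d\ge3$, the Bertini theorem of [KA] gives a complete intersection surface $Y\subset X$ that contains the support of $z$ and is smooth outside the finitely many singular points of that support. Such a surface is normal. If $d=2$, put $Y=X$.

Choose a projective resolution $X'\to Y$ on which all curves in the total transform of the support are smooth. The strict transform of $z$ has a divisor of degree zero on each fibre. The fibres are connected, and Jacobians over $\mathbb F$ have only torsion points. So we can add exceptional terms to obtain a cycle on $X'$ that pushes forward to $z$.

Proper pushforward preserves boundaries. We may thus assume that $X$ is a surface and that $z$ is supported on smooth curves.

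**Step 2: reduction to one linear system.** Let $C$ be a smooth curve on $X$, and let $f\in\mathbb F(C)^\times$. We claim that, for all large $k$, the chain $(C,f)$ is congruent modulo boundaries to a chain on smooth members of $|\mathcal L|$.

Choose a rational function $h$ with divisor $C+C'-C''$, where $C'$ and $C''$ are general smooth very ample curves. Then $E=C+C'+C''$ has normal crossings, and $f$ is a unit at its nodes on $C$. After replacing $f$ by a power, we may assume that $f=1$ at those nodes. Extend $f$ by $1$ on $C'$ and $C''$ to a rational function $\phi$ on $E$.

For large $k$, choose a section $\bar t$ of $\mathcal L|_E$ that is nonzero at the nodes and vanishes on the polar divisor of $\phi$. Put $\bar s=\phi\bar t$. For large $k$, both sections lift to $X$, and $\mathcal L(-E)$ is very ample.

General lifts $s,t$ lie in $S$. Indeed, being singular at a given point outside $E$ imposes three conditions on the lift. Being singular at one of the finitely many zeros on $E$ is a proper condition, since $E$ is smooth there.

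The tame symbol of $\{s/t,h\}$ is $\pm(C,f)$ plus terms on $C_s$ and $C_t$. This proves the claim. We may now assume that $z$ is supported on smooth members of $|\mathcal L|$.

**Step 3: duality.** Let $\omega$ be a $\mathbb Q$-linear functional on chains that vanishes on boundaries. It suffices to show that $\omega(z)=0$.

The divisor map is injective on $\mathbb F(C_s)^\times\otimes\mathbb Q$. So there are rational numbers $w(x,s)$, depending only on $x$ and $C_s$, with
$$\omega(C_s,f)=\sum_x\operatorname{ord}_x(f)\,w(x,s).\tag{10}$$
For transverse curves $C_s,C_t$, let $[s,t]$ denote the left side of (4). Applying $\omega$ to the tame symbol of $\{s/s',t/t'\}$ gives
$$[s,t]-[s,t']-[s',t]+[s',t']=0$$
whenever all four terms are defined.

Any finite set of our curves has a common transverse member of $S$. Fix $s_0$, and define $b_1(s)=[s,t]-[s_0,t]$ using any such $t$. The four-term identity shows that $b_1$ is well defined and that $[s,t]-b_1(s)$ is a function $b_2(t)$. Since $[s,t]=-[t,s]$, we get
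$$[s,t]=b(s)-b(t),\qquad b=(b_1-b_2)/2.$$

Replace $w(x,s)$ by $w(x,s)-b(s)/N$. This preserves (10) and makes (4) hold. By Proposition 5.1, $w(x,s)=a(x)$ for some function $a$. Therefore $\omega(z)=a(\operatorname{div}z)=0$, which proves the first assertion of Theorem C.

**Step 4: finiteness.** Let $X$ be a smooth projective geometrically connected surface over $\mathbb F_q$. The graded pieces of $K_1(X)$ are subquotients of $H^c(\mathcal G_{c+1}(X))$ for $c=0,1,2$.

For $c=0$ this group is $\mathbb F_q^\times$, and for $c=2$ it is again $\mathbb F_q^\times$ [Ak]. For $c=1$ it is $H^3(X,\mathbb Z(2))$, which we have just shown to be torsion. Its torsion subgroup is a quotient of $H^2_{\text{ét}}(X,\mathbb Q/\mathbb Z(2))$, by the Merkurjev–Suslin theorem and, for the $p$-part, by [GeL]. That étale group is finite [CSS, §2]. Hence $K_1(X)$ is finite. ∎

### 5.3. Proof of Corollary D

(1) In dimension at most one, $K_0'$ and $K_1'$ are finitely generated [Gra]. By localization, finite generation of $K_1'(Y)$ therefore depends only on the function fields of the two-dimensional components of $Y$. These fields have smooth projective models, to which Theorem C applies.

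(2) Let $X\to B$ be a regular projective model of $C$ over the smooth projective curve $B$ with function field $k$. An element of $V(C)$ is represented by a chain $z$ on horizontal curves of $X$, with total norm $1$.

The divisor of $z$ then has degree zero on every closed fibre. The fibres are connected curves over finite fields, so a multiple of $z$ can be completed to a cycle by adding vertical terms. By Theorem C, a further multiple is a sum of tame symbols. Restricting to the generic fibre shows that the given element of $V(C)$ is torsion. ∎
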